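\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=20truemm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem*{MQues}{Main Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Setup}{Setup}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\def\hvol{\widehat{\operatorname{vol}}}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\G{\mathbb{G}}\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}\def\A{\mathbb{A}}\def\P{\mathbb{P}}\def\T{\mathbb{T}}
\def\O{\mathcal{O}}\def\X{\mathcal{X}}\def\Y{\mathcal{Y}}\def\D{\mathcal{D}}
\def\W{\mathcal{W}}\def\cS{\mathcal{S}}\def\cZ{\mathcal{Z}}\def\cT{\mathcal{T}}
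\def\fa{\mathfrak{a}}\def\fu{\mathfrak{u}}

\begin{document}

\title[Bubbling in families]{Canonical bubbles in families\\ and multiscale moduli of K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the algebraic bubbles of a degeneration of klt pairs are canonical, and we construct them over a base of any dimension. When the cones involved are quasi-regular, they form universal families over a canonical iterated weighted blow up of the base. For K\"ahler--Einstein surfaces, this blow up determines the metric bubbles along arbitrary non-collapsing sequences, and yields the multiscale moduli proposed by de Borbon and Spotti. In higher dimensions such an algebraic space need not exist: there is none for Ricci-flat quintic threefolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

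The subject of this paper is the dependence of bubbles on the degeneration which produces them. A bubble is either a rescaled pointed Gromov--Hausdorff limit of non-collapsing K\"ahler--Einstein metrics \cite{DS2, Sun}, or its algebraic counterpart, constructed by Odaka \cite{Od1} after proposals in \cite{Sun, dBS}. The ground field is $\C$.

\begin{Setup}\label{Setup}
Fix positive integers $n$ and $m$. A \emph{family} over a normal variety $S$ consists of a flat affine morphism $\X\to S$ of finite type whose fibers are normal $n$-dimensional varieties, a section $\sigma$, and an effective $\Q$-divisor $\D$ containing no fiber. We require that $m(K_{\X/S}+\D)$ is Cartier and that every fiber is klt. We write $\hvol(\X_s)$ for the local volume of $(\X_s,\D_s)$ at $\sigma(s)$, and $S^\circ\subset S$ for the open set where it is maximal. Sections and boundaries are usually omitted from the notation.
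\end{Setup}

The main theorem of \cite{Od1} treats the case where $S$ is a curve, $\D=0$ and the fibers are Gorenstein. It replaces the central fiber by a \emph{minimal bubble}. This is a negative weight deformation of the K-semistable cone of the singularity, and it has strictly larger local volume. Iteration gives a finite chain of bubbles. The construction starts from an embedding of the family, and is shown there to be canonical only under extra conditions.

For flat conical metrics on $\P^1$, de Borbon and Spotti \cite{dBS} found that a single modification of the moduli space records the bubbles of all degenerations. It is the map from the Deligne--Mumford to the Deligne--Mostow compactification. They proposed to look for such \emph{multiscale moduli} in general (see also \cite{Sp}). Tazoe \cite{Ta} constructed an analytic candidate for polarized K3 surfaces by means of periods.

\begin{MQues}[cf.\ \cite{dBS, Sp}]
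Is there a proper birational modification of $S$ such that the bubbles of a degeneration depend only on its limit point in the modification?
\end{MQues}

Our first result removes from Odaka's construction the restrictions on the base and on the singularities, as well as the dependence on the embedding.

\begin{Thm}\label{intro.alg}
For any family as in Setup \ref{Setup}, the following hold.
\begin{enumerate}
\item (Theorem \ref{canon}) Along any arc in $S$ there is a finite chain of models whose central fibers are the successive minimal bubbles. It depends on no choices.
\item (Theorem \ref{base}) There is a quotient stack $\cS\to S$ of finite type, isomorphic to $S$ over $S^\circ$, which carries families $\X_1,\dots,\X_k$, the last of constant local volume. Every arc meeting $S^\circ$ has a distinguished lift to $\cS$, and its chain is obtained by pulling back these families.
\item (Theorem \ref{base}) Suppose that the cones which occur are quasi-regular, as is automatic for $n\le 2$. Then $\cS\to S$ is a canonical composite of weighted blow ups. In particular, $\cS$ is a Deligne--Mumford stack, proper over $S$.
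\end{enumerate}
\end{Thm}

Our second result answers the Main Question for metric bubbles, viewed as complex varieties. The answer depends on the dimension.

\begin{Thm}\label{intro.met}
\begin{enumerate}
\item (Theorem \ref{surf}, Corollary \ref{surf.tree}) For non-collapsing polarized K\"ahler--Einstein surfaces the answer is yes. Along any sequence which converges in $\cS$, the metric bubbles are the algebraic bubbles over the limit point. Forgetting base points, all the bubbles are determined by the limit in a canonical projective modification of the base.
\item (Theorem \ref{quintic}) For each $n\ge3$ the answer is no, even for degenerations along curves and even without base points. For $n=3$ it fails for the Ricci-flat metrics on smooth quintic threefolds.
\end{enumerate}
\end{Thm}

The following example shows the cause of the failure.

\begin{ex}\label{ex.intro}
Consider the family $xy=z^2w+s_1z+s_2w$ over $\A^2$, with the zero section. The central fiber is a toric cone, and its normalized volume is minimized by the weights
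\begin{equation}\label{spp}
\wt(w)=3-\sqrt3,\qquad \wt(z)=\sqrt3,\qquad \wt(x)=\wt(y)=\tfrac12(3+\sqrt3)
\end{equation}
(cf.\ \cite[Appendix]{LX}). Thus $s_1$ and $s_2$ have weights $3$ and $2\sqrt3$. Along the curve $(t^p,t^q)$, rescaling produces the bubble
\[
Z_+=\{xy=z^2w+z\}\ \text{ if } \tfrac qp>\tfrac2{\sqrt3},\qquad
Z_-=\{xy=z^2w+w\}\ \text{ if } \tfrac qp<\tfrac2{\sqrt3}.
\]
The first is smooth and the second has two nodes. No algebraic modification of the plane separates curves along an irrational slope.
\end{ex}

The idea of modifying a family by a torus action, and of handling an irrational Reeb vector through a small rational cone, comes from \cite{Od1, Od2}, after \cite{AHLH}. These works operate in a given algebraic stack, while klt singularities have infinite dimensional deformation spaces and automorphism groups. We work instead with finitely many equations, and show that different choices lead to the same models. The bubble compactification in \cite{Ji} concerns non-klt surface singularities, and is a different construction.

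Corollary \ref{curve} extends Odaka's second, polystable, step to pairs. It gives an inequality of local volumes where \cite[Theorem 2.4]{Od1} states an equality; Example \ref{ex.strict} explains why. We do not claim that this second step is canonical. Nor do we identify metric and algebraic bubbles in dimension $n\geq3$, beyond Theorem \ref{quintic}.

\section{Minimal bubble along an arc}

\subsection{Review of the basics}

The local volume of a klt singularity $x\in(X,D)$ is the infimum of $A(v)^n\operatorname{vol}(v)$ over the valuations $v$ centered at $x$, where $A$ is the log discrepancy \cite{Li}. We use the following known results.

\begin{Thm}\label{known}
\begin{enumerate}
\item\label{k1} (\cite{Bl, Xu, LX, XZ1, XZ2}) There is a unique minimizer $v$ with $A(v)=n$. It is quasi-monomial, and $\gr_v\O_{X,x}$ is finitely generated. The induced degeneration $o\in(W,D_W)$ is klt and has the same local volume. Its normalized minimizer is given by the grading.
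\item\label{k2} (\cite{BL, Xu}) In a family, the local volume is constructible and lower semicontinuous.
\item\label{k3} (\cite[Theorem 1.1]{Ch}) In a family of constant local volume, there are ideals $\fa_\lambda\subset\O_\X$, cosupported on the section, with $\O_\X/\fa_\lambda$ flat over the base, which restrict on each fiber to the ideals $\{v\ge\lambda\}$ of its minimizer.
\item\label{k4} (\cite[Theorem 1.2]{XZ3}) For fixed $n$ and $m$, the local volumes form a subset of $(0,n^n]$ with no positive accumulation point.
\end{enumerate}
\end{Thm}

We call $W$ the \emph{cone} of the singularity. It is \emph{quasi-regular} if $v$ has rational rank one. This always holds for $n\le2$, since a two-dimensional cone of rank two would be a simplicial toric pair, and those have rational minimizers.

We encode the boundary by the line bundle $L=\O(m(K_{\X/S}+\D))$ and the natural map
\[
\Pi\colon(\Omega^n_{\X/S})^{\otimes m}\to L.
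\]
On the smooth locus of $\X\to S$, its zero divisor is $m\D$. For a section $\ell$ of $L^{-1}$, we view $\ell\Pi$ as an operator which takes $mn$ functions to a function and is a derivation in each of them. Below, an \emph{operator} always means such a map $(\Omega^n)^{\otimes m}\to\O$.

\begin{lem}\label{order}
Let $v$ be a valuation centered at $x$ whose graded ring is finitely generated and normal of dimension $n$, and let $\ell$ generate $L^{-1}$ at $x$. Then
\[
v\bigl(\ell\Pi(g_1,\dots,g_{mn})\bigr)\ge\textstyle\sum v(g_i)-mA(v).
\]
The induced operator $\Pi_W$ of degree $-mA(v)$ on the graded ring is nonzero, and defines the degeneration $D_W$ of $D$.
\end{lem}

\begin{proof}
Suppose first that $v$ has value group $\Z$, and let $\omega$ be the pluricanonical form dual to $\ell$. The central fiber of the Rees degeneration has log discrepancy $A(v)+1$ over $(X,D)\times\A^1_t$. So $t^{-mA(v)}\omega$ generates the relative $m(K+D)$ along that fiber, which is the assertion. In general $v$ is Abhyankar, hence quasi-monomial, and nearby rational weights give the same graded ring \cite[\S2]{LX}. By the Leibniz rule it suffices to test on finitely many generators. All the quantities involved are then rational linear functions of the weights near $v$, so the assertion follows from the rational case.
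\end{proof}

Let $V=\C[[t^{\R_{\ge0}}]]$ be the valuation ring of Hahn series. Its fraction field $K$ is algebraically closed, and its valuation $\ord$ has value group $\R$. An \emph{arc} in $S$ is a morphism $\Spec V\to S$ over $\C$; germs of curves are examples. A \emph{family over $V$} is a flat, finitely presented affine $V$-scheme with a section and a pair $(L,\Pi)$, both of whose fibers are klt pairs of dimension $n$.

\subsection{Negative weight deformations}

The following is a pointed logarithmic form of a notion from \cite{CH, Od2}.

\begin{defn}
A \emph{negative deformation} of a cone $W$ is a pointed affine scheme $z\in Z$ with an increasing degree filtration on $\O(Z)$, an isomorphism $\gr\O(Z)\simeq\O(W)$, and an operator $\Pi_Z$ of degree $-mn$ with leading term $\Pi_W$. It is \emph{trivial} if it is isomorphic to $o\in W$ compatibly with these data. Otherwise we call it a \emph{bubble}, with cone $W$ at infinity.
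\end{defn}

Since $W$ is a normal variety, so is $Z$. The operator defines a boundary with $m(K_Z+D_Z)\sim0$.

Embed $W$ homogeneously in $\A^l=\Spec P$, where $P=\C[z_1,\dots,z_l]$ and $z_i$ has a weight $w_i>0$ in the value group of $v$. Let $f_1,\dots,f_k$ be homogeneous generators of its ideal. Let $f_0\in\Theta:=(\bigwedge^n\operatorname{Der}P)^{\otimes m}$ be a homogeneous element restricting to $\Pi_W$. We grade
\[
E:=\Theta\oplus P^{\oplus k}
\]
by shifting each summand so that $f=(f_0,\dots,f_k)$ has weight $0$. The space $E_{<0}$ is finite dimensional. We fix a monomial basis $\{e\}$ of it, and write $-a_e$ for the weight of $e$. For a ring $A$, we say that $F\in A\otimes E$ \emph{describes} a subscheme of $\A^l_A$ with an operator if $F_1,\dots,F_k$ vanish on the subscheme and $F_0$ restricts to the operator. Every negative deformation is described by some $f+u$ with $u\in E_{<0}$, with base point the origin.

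\begin{lem}\label{limit}
Let $B$ be an integral scheme. Let $Y\subset\A^l_B$ be an integral closed subscheme which contains the zero section and has generic fiber of dimension $n$. Suppose that $G$ describes $Y$ with some operator, and that $G(b)\in f+E_{<0}$ at a $\C$-point $b$. Then $Y_b$ is cut out by $G_1(b),\dots,G_k(b)$. With the origin and $G_0(b)$, it is a negative deformation of $W$.
\end{lem}

\begin{proof}
Semicontinuity of the fiber dimension along the zero section gives $\dim Y_b\ge n$. The graded ring of $\O(Y_b)$ for the weighted degree is a quotient of the $n$-dimensional domain $\O(W)$, so it equals $\O(W)$. Thus the leading terms of the $G_j(b)$ generate those of the ideal of $Y_b$, and the assertions follow.
\end{proof}

\begin{lem}\label{gap}
A negative deformation $Z$ of $W$ is klt and satisfies $\hvol(Z)\ge\hvol(W)$. Equality holds only if $Z$ is trivial.
\end{lem}

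\begin{proof}
Let $f+\sum u_ee$ describe $Z$. Choose a homomorphism $\zeta$ from the value group to $\Z$ which is positive on all $w_i$ and $a_e$. Let $\cZ\subset\A^l\times\A^1$ be the closure of the set of points $((t^{\zeta(w_i)}z_i)_i,t)$ with $(z_i)\in Z$ and $t\ne0$. It is described by $f+\sum t^{\zeta(a_e)}u_ee$, so its central fiber is $W$ by Lemma \ref{limit}. The $\G_m$-action contracts $\cZ$ to the vertex of $W$. Hence $Z$ is klt by inversion of adjunction, and Theorem \ref{known}\eqref{k2} gives the inequality.

Suppose equality holds, and take the ideals $\fa_\lambda$ of Theorem \ref{known}\eqref{k3} on $\cZ$. They are $\G_m$-invariant by the uniqueness of minimizers. So $\O_\cZ/\fa_\lambda$ is an equivariant vector bundle on $\A^1$. Monomials which form a basis of $\O(W)_{<\lambda}$ are semi-invariant sections, and form a basis at $t=0$. They therefore form a basis at $t=1$. This means that
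\[
\O(Z)=\{\deg<\lambda\}\oplus\{v_Z\ge\lambda\}\qquad\text{for all }\lambda,
\]
where $v_Z$ is the minimizer at $z$. Hence the spaces $\{\deg\le\lambda\}\cap\{v_Z\ge\lambda\}$ grade the ring $\O(Z)$, and identify $(Z,z)$ with $(W,o)$. The operator $\Pi_Z$ lowers degrees by at least $mn$. By Lemma \ref{order} it lowers $v_Z$ by at most $mn$. So it is homogeneous, and equals $\Pi_W$.
\end{proof}

\subsection{Construction and canonicity}

Let $X$ be a family over a ring $A$, and $s_0$ a closed point of $\Spec A$. Here $A$ is either $V$ or the ring of a normal affine variety. Let $W$ be the cone of $X_{s_0}$.

\begin{defn}
A \emph{presentation at $s_0$} consists of a closed embedding $X\subset\A^l_A$ taking the section to zero, weights $w_i$ as above, and an element $F\in A\otimes E$, such that:
\begin{enumerate}
\item the weighted order at the origin induces the minimizer of $X_{s_0}$;
\item $F$ describes $(X,\ell\Pi)$, for a section $\ell$ of $L^{-1}$ without zeros on the section;
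\item $F(s_0)\in f+E_{>0}$, with $f$ as above for the induced embedding of $W$.
\end{enumerate}
We write $F^{(b)}$ for the part of weight $b$, and call $u=\sum_{b<0}F^{(b)}=\sum u_ee$ the \emph{tail}.
\end{defn}

Presentations exist after shrinking the base. Indeed, lift homogeneous generators of $\O(W)$, and enlarge them to generators of $\O(X)$. Then lift equations with the required initial terms, and use Lemma \ref{order} to find $F_0$.

Now let $A=V$. Put $\alpha(F)=\min_e\ord(u_e)/a_e\in(0,\infty]$. For a real number $0<s\le\alpha(F)$, put
\[
R(s)=V[t^{-sw_1}z_1,\dots,t^{-sw_l}z_l]\subset\O(X_K),\qquad X(s)=\Spec R(s).
\]
This scheme is flat and of finite type over $V$, hence finitely presented \cite[I.3.4.7]{RG}. We equip it with the pullback of $L$ and with $t^{smn}\Pi$. It is described by $\sum_bt^{sb}F^{(b)}$, and $\ell$ is a unit along its central fiber. By Lemmas \ref{limit} and \ref{gap}, $X(s)$ is a family. Its central fiber is $W$ for $s<\alpha(F)$, and is a negative deformation of $W$ for $s=\alpha(F)$.

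\begin{Thm}[Canonicity of bubbles]\label{canon}
Let $X$ be a family over $V$.
\begin{enumerate}
\item\label{c1} Two presentations $F,F'$ give the same subring $R(s)$ for all $s\le\min(\alpha(F),\alpha(F'))$, and the same degree filtration on the central fiber.
\item\label{c2} The numbers $\alpha(F)$ have a maximum $\alpha(X)\in(0,\infty]$. A presentation with $\alpha(F)<\infty$ attains it if and only if the central fiber of $X(\alpha(F))$ is a bubble.
\item\label{c3} If we repeatedly replace $X$ by $X(\alpha(X))$, we reach $\alpha=\infty$ after finitely many steps.
\end{enumerate}
\end{Thm}

We call the resulting sequence of models, or of their central fibers, the \emph{chain} of $X$. For the proof we first remove the part of the tail which comes from changes of coordinates.

Let $U$ be the group of automorphisms of $E$ generated by the following two kinds of maps:
\begin{itemize}
\item substitutions $z_i\mapsto z_i+p_i(z)$, where $p_i(0)=0$ and $p_i$ has weighted degree less than $w_i$;
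\item maps $F_j\mapsto F_j+\sum_{i\ge1}b_{ji}F_i$ $(j\ge0)$, where the matrix $(b_{ji})$ strictly lowers weights on $E$.
\end{itemize}
It is a finite dimensional unipotent group, and its Lie algebra $\fu$ is negatively graded. Choose a graded complement $N$ of $\fu f$ in $E_{<0}$. We call a presentation \emph{reduced} if $u\in A\otimes N$.

\begin{lem}\label{reduced}
\begin{enumerate}
\item Reduced presentations exist over $V$, and over an \'etale neighborhood of any point of a normal variety.
\item A negative deformation described by $f+u$ with $u\in N\setminus\{0\}$ is a bubble.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a graded subspace $\fu_1\subset\fu$ which maps isomorphically onto $\fu f$. For $c\in\fu_1$, consider the equation $(\exp(c)F)_{<0}=0$ in $E_{<0}/N$. At $s_0$ it has the solution $c=0$. Its derivative there sends a homogeneous $c$ to $cf$ plus terms of higher weight, so it is invertible. Thus the equation defines a scheme which is \'etale over the base at $(s_0,0)$. Over $V$ it has a section by Hensel's lemma. The presentation $\exp(c)F$ is reduced.

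(2) A trivialization lifts to a substitution of the first kind. After this substitution, the lower order terms have coefficients in the ideal of $W$, so a map of the second kind removes them. Hence $f+u=\exp(c)f$ for some nonzero $c\in\fu$. Choose $c$ so that the weight of its top component $c'$ is as low as possible. Then $c'f\ne0$, since otherwise $\exp(c)\exp(-c')$ would be a better choice. So $c'f$ is the top component of $u$. It lies in $N\cap\fu f=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canon}]
We prove \eqref{c1} by continuity in $s$. Primes refer to $F'$.

First let $s$ be small. On the central fiber we have $v(z_i')\ge w_i'$. So $z'_i$ is a polynomial in $z$ whose terms of weight less than $w_i'$ have coefficients in the maximal ideal of $V$. Hence $t^{-sw_i'}z_i'\in R(s)$ for small $s$. By symmetry, $R(s)=R'(s)$ for small $s$.

Next we show that $R(s)$ is determined by the rings $R(s-\epsilon)$. As $X(s)$ has an integral central fiber, its local ring at the generic point of that fiber is a valuation ring. The valuation $v_s$ extends $\ord$, has value group $\R$, and satisfies $R(s)=\{g\in\O(X_K)\mid v_s(g)\ge0\}$. Let $v_s(g)=0$, and let $d$ be the degree of the restriction of $g$ to the central fiber. Write $g$ as a polynomial in the $t^{-sw_i}z_i$ whose reduction has weighted degree $d$. For small $\epsilon>0$, the function $t^{\epsilon d}g$ lies in $R(s-\epsilon)$. It restricts to the leading term of this reduction, which is nonzero on $W$. Thus
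\[
v_{s-\epsilon}(g)=-\epsilon d.
\]
So $v_s$ is left continuous in $s$, and its left derivative gives the degree filtration.

It follows that the largest interval starting at $0$ on which $R=R'$ is either $(0,\infty)$ or of the form $(0,s_1]$. Suppose that $s_1<\min(\alpha(F),\alpha(F'))$. Then the central fiber of $X(s_1)$ is the cone, in both sets of coordinates. By Theorem \ref{known}\eqref{k1}, both sets of weights induce its unique minimizer. So the rescalings of $F$ and $F'$ are presentations of $X(s_1)$. The case of small $s$ then extends the equality beyond $s_1$, a contradiction. This proves \eqref{c1}.

Suppose that the central fiber of $X(\alpha(F))$ is a bubble. By Lemma \ref{gap} its local volume exceeds that of $W$, so \eqref{c1} excludes $\alpha(F')>\alpha(F)$. By Lemma \ref{reduced}, a reduced presentation either has this property or has $\alpha(F)=\infty$. Together with \eqref{c1}, this gives \eqref{c2}. Finally, \eqref{c3} follows from Lemma \ref{gap} and Theorem \ref{known}\eqref{k4}.
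\end{proof}

\section{Bubbles over a general base}

\subsection{Setup and statement}

For a finitely generated subgroup $M\subset\R$, let $T=\Hom(M,\G_m)$, and write $\theta^a$ for the character given by $a\in M$. The inclusion $\xi\in\Hom(M,\R)$ lies on no rational hyperplane. So there are arbitrarily narrow regular cones $\tau$ containing $\xi$ in their interior; we call such cones \emph{small}. The toric variety $U_\tau$ is an affine space. For $s\in\R$, let $t^{s\xi}\in T(K)$ be the point with $\theta^a=t^{sa}$. If $M$ has rank one, there is only one $\tau$, and $U_\tau=\A^1$.

\begin{Thm}[Universal family of bubbles]\label{base}
Let $\X\to S$ be a family. There are data $(M_i,T_i,\xi_i,\tau_i)_{1\le i\le k}$ as above, a normal variety $\tilde S$ with an action of $\T=\prod T_i$, an equivariant morphism $\tilde S\to S\times\prod U_{\tau_i}$, and equivariant families $\X_0=\X\times_S\tilde S,\X_1,\dots,\X_k$ with the following properties. Let $\Delta_i\subset\tilde S$ be the preimage of the toric boundary of $U_{\tau_i}$.
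\begin{enumerate}
\item\label{b1} The preimage of $S^\circ$ is $\tilde S\setminus\bigcup\Delta_i=S^\circ\times\T$. Away from $\Delta_i$ we have $\X_i=\X_{i-1}$. For $b\in\Delta_i$, the fiber $\X_{i,b}$ is a bubble, whose cone at infinity is the cone of $\X_{i-1,b}$. The family $\X_k$ has constant local volume.
\item\label{b2} Let $\gamma$ be an arc with generic point in $S^\circ$. There are unique $\alpha_i\ge0$ such that $(\gamma,t^{\alpha_1\xi_1},\dots,t^{\alpha_k\xi_k})$ extends to an arc $\tilde\gamma$ in $\tilde S$. The chain of $\gamma^*\X$ consists of the $\tilde\gamma^*\X_i$ with $\alpha_i>0$.
\item\label{b3} The only choices made are those of the small cones $\tau_i$. For given $M_i$ and small $\tau_i$, each step commutes with smooth base change.
\item\label{b4} Suppose that, for every germ of a curve meeting $S^\circ$, all the bubbles in its chain have quasi-regular cones at infinity. Then every $M_i$ has rank one, so no choice is made. The stack $\cS=[\tilde S/\T]$ is obtained from $S$ by $k$ weighted blow ups. It is Deligne--Mumford and proper over $S$, and its coarse space is projective over $S$.
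\end{enumerate}
\end{Thm}

Example \ref{ex.intro} shows that the hypothesis in \eqref{b4} cannot be dropped.

\subsection{Details of the construction}

Let $\nu$ be the minimum of the local volume on $S$, and $\Sigma$ the closed set where it is attained. We may assume $\Sigma\ne S$. Fix $s_0\in\Sigma$, and replace $S$ by an affine \'etale neighborhood carrying a reduced presentation at $s_0$. Let $M$ contain the value group at $s_0$. Take $\tau$ so small that the $w_i$, the $a_e$ and the positive weights occurring in $F$ are positive on $\tau\setminus\{0\}$. The corresponding characters then vanish exactly on the toric boundary. Put $\tilde u_e=\theta^{-a_e}u_e$, and define
\begin{align*}
B&=\text{the normalization of }\Spec\O(S\times U_\tau)[\tilde u_e]_e,& B^\circ&=B\setminus\{\tilde u=0\},\\
Y&=\Spec\O(B)[\theta^{-w_i}z_i]_i,
\end{align*}
where the rings are taken inside $\O(S\times T)$ and $\O(\X\times T)$. We equip $Y$ with the pullback of $L$ and with $\theta^{mn}\Pi$. It is described by $G=\sum_b\theta^bF^{(b)}$. Let $\Delta\subset B$ be the preimage of the toric boundary. Away from $\Delta$, the morphism $Y\to B$ is $\X\times T\to S\times T$.

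\begin{prop}\label{local}
After shrinking $S$ around $s_0$, the following hold.
\begin{enumerate}
\item $\Sigma=\{u=0\}$, and $F$ is a presentation at every point of $\Sigma$.
\item $Y\to B$ is a family. For $b\in\Delta$ over $s$, the fiber $Y_b$ is a negative deformation of the cone of $\X_s$.
\item $B^\circ=\{b\in B\mid\hvol(Y_b)>\nu\}$.
\end{enumerate}
These properties persist when $M$ is enlarged or $\tau$ is shrunk.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\Sigma'=\{u=0\}$, with its reduced structure. Let $\W\subset\A^l\times\Sigma'$ be cut out by $F_1^{(0)},\dots,F_k^{(0)}$. Each fiber $\W_s$ contains the weighted tangent cone of $\X_s$, so it has dimension at least $n$.

Pull $\W$ back to a germ of a smooth curve through $s_0$. The flat limit of the generic fiber is a subscheme of $W$ of dimension at least $n$, so it is $W$. Thus each graded piece of $\O(\W)$ has constant rank along every such germ, and is locally free at $s_0$. Flatness and normality of the fibers are open conditions near the vertex of $W$, and the grading spreads them over whole fibers. After shrinking, every $\W_s$ is therefore a normal variety with the Hilbert function of $W$, and $F_0^{(0)}(s)$ is nonzero on it.

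It follows that $\W_s$ is the weighted tangent cone of $\X_s$. So the weights induce a valuation on $\X_s$, with the same volume as at $s_0$. Its log discrepancy is $n$ by Lemma \ref{order}. Its normalized volume is thus the minimum $\nu$, so it is the minimizer. Hence $\Sigma'\subset\Sigma$, and $F$ is a presentation along $\Sigma'$.

\emph{Step 2.} A point $b\in\Delta$ lies over some $s\in\Sigma'$, and $G(b)=F^{(0)}(s)+\tilde u(b)$. So Lemmas \ref{limit} and \ref{gap} apply to $Y_b$. Now $Y\to B$ is equidimensional with reduced fibers, and $B$ is normal. Hence it is flat \cite[14.4.4, 15.2.3]{EGA}. Since $\ell$ is a unit along the fibers over $\Delta$, we obtain (2).

\emph{Step 3.} If $\tilde u(b)=0$, then $Y_b$ is $\X_s$ or $\W_s$ for some $s\in\Sigma'$, and has local volume $\nu$. Let $Q\subset B^\circ$ be the closed $T$-invariant set where the local volume is $\nu$. By Lemmas \ref{reduced} and \ref{gap}, it has no point over $s_0$.

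Let $\theta_1,\dots,\theta_r$ be the coordinates of $U_\tau$. Over the set where all $|u_e|\le1$, every $T$-orbit in $B^\circ$ meets
\[
\{|\theta_1|\le1,\dots,|\theta_r|\le1,\ \max_e|\tilde u_e|=1\}.
\]
Indeed, outside $\Delta$ we can move to $\theta=1$ and then decrease $\theta_1$. If $\theta_i=0$, we first make the other coordinates small. We then use the $i$-th factor of $T$, which fixes $\theta$ and acts on $\tilde u$ with negative weights. The displayed set is proper over $S$. So the image of $Q$ misses a Euclidean neighborhood of $s_0$. Being constructible, it misses a Zariski neighborhood, and we shrink $S$ so that $Q$ is empty. This gives (3). Taking $\theta=1$ gives $\Sigma\subset\Sigma'$, and hence (1).

For larger $M$ and smaller $\tau$, the new $B$ maps to the old one, and $Y$, $\Delta$ and $\tilde u$ are pulled back. This gives the last assertion.
\end{proof}

To glue these local pieces, we must pass from the direction $\xi$ to a cone around it.

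\begin{lem}\label{cone}
Let $g,g_1,\dots,g_N$ be functions on a normal affine variety $Q$, and let $a,a_1,\dots,a_N\in M$ be positive. Suppose that $\ord g\ge a\min_i(\ord g_i/a_i)$ along every arc in $Q$. Then $\theta^{-a}g$ is integral over $\O(Q\times U_\tau)[\theta^{-a_i}g_i]_i$ for all small $\tau$.
\end{lem}

\begin{proof}
We may assume that the functions are nonzero. Take a log resolution of $Q$ and their divisors. Let $\mu$ be a divisorial valuation which is nonnegative on the given ring, and let $\zeta\in\tau$ be its restriction to characters. We must show that $\mu(g)\ge\zeta(a)$, and may assume $\zeta\ne0$.

At the center of $\mu$ on the resolution, $g$ and $g_i$ are units times monomials $y^p$ and $y^{p_i}$ in equations of the boundary components. For small $\tau$ we have $\zeta(a_i)>0$, so $p_i\ne0$. Then $\mu(g)\ge\phi(\zeta)$, where
\[
\phi(\zeta)=\min\{\langle p,x\rangle\mid x\ge0,\ \langle p_i,x\rangle\ge\zeta(a_i)\text{ for all }i\}.
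\]
The arcs $y_j=t^{x_j}$ show that $\phi(\xi)\ge a$. The function $\phi$ is homogeneous and rational piecewise linear, and $\xi$ lies on no rational hyperplane. So near $\xi$, the difference $\phi(\zeta)-\zeta(a)$ is a rational linear form, which is either zero or positive at $\xi$. Only finitely many functions $\phi$ occur, one for each stratum, so one small $\tau$ works for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{base}]
Cover $\Sigma$ by finitely many charts as in Proposition \ref{local}. Let $M$ be generated by the value groups of the minimizers along $\Sigma$. It is finitely generated, by Step 1 above. Over $S\setminus\Sigma$ we put $B=B^\circ=(S\setminus\Sigma)\times T$, and let $Y$ be the pullback of $\X$. This agrees with the charts, because $\Delta$ lies over $\Sigma$.

Let $\gamma$ be an arc in a chart, and put $\alpha=\min_e\ord(u_e)/a_e$. The point $(\gamma,t^{s\xi})$ extends to an arc in $B$ exactly when $0\le s\le\alpha$, and to an arc in $B^\circ$ exactly when $s=\alpha$. If $\gamma$ is not centered on $\Sigma$, then $\alpha=0$. Otherwise, the pullback of $Y$ is $(\gamma^*\X)(s)$ by flatness. Then Proposition \ref{local}(3) and Theorem \ref{canon}\eqref{c2} give $\alpha=\alpha(\gamma^*\X)$. So $\alpha$ does not depend on the chart. By Lemma \ref{cone}, for small $\tau$ the rings $\O(B)$ agree on overlaps.

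The variety $Y$ is normal. So it is the normalization of $\Spec\O(\X\times U_\tau)[\tilde u_e,\theta^{-w_i}z_i]$. Take an arc in $\X$ over an arc $\gamma$ in an overlap, and let $0<s\le\min(\alpha,\min_i\ord(z_i)/w_i)$. This arc is a $V$-point of $(\gamma^*\X)(s)$. By Theorem \ref{canon}\eqref{c1}, the coordinates of the other chart satisfy $\ord z_i'\ge sw_i'$. Lemma \ref{cone}, applied to $\X$, now shows that the rings $\O(Y)$ agree on overlaps too. So do the sets $B^\circ$, by Proposition \ref{local}(3).

By \'etale descent, we obtain a normal $T$-variety $S_1=B^\circ$ over $S$, with an equivariant family all of whose local volumes exceed $\nu$. The same comparison shows that, for small $\tau$, the result is independent of the charts and commutes with smooth base change. In particular, it is equivariant under any algebraic group acting on the family.

We repeat the construction over $S_1$, and so on. The generic local volume does not change and the minimum increases. By Theorem \ref{known}\eqref{k4}, the local volume is constant over some $\tilde S=S_k$. Assertions \eqref{b1}--\eqref{b3} follow by induction.

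For \eqref{b4}, suppose that $M_1,\dots,M_i$ have rank one. Any $b\in S_i$ is the center of a germ of a curve meeting $S^\circ\times\G_m^i$. After we translate by an element of $\G_m^i(\C[[t]])$, its torus coordinates become powers of $t$. It is then the lift in \eqref{b2} of its image in $S$. So the cones along the next minimal stratum are quasi-regular. Their value groups contain $mn$, and hence $M_{i+1}\subset\Q$.

In rank one, $\O_B$ is a finitely generated extended Rees algebra $\bigoplus_aJ_a\theta^{-a}$ of ideals on the base. So $[B^\circ/\G_m]$ is the stack-theoretic weighted blow up along $J_\bullet$ \cite{QR}. This gives the remaining assertions.
\end{proof}

\begin{Rem}\label{nonaffine}
The construction depends only on a neighborhood of the section. Indeed, replace $\X$ by $\{h\ne0\}$, where $h\circ\sigma=1$. We can add to a presentation the coordinate $y=h^{-1}-1$, of weight $\min w_i$, and the equation $hy+h-1$. The tail does not change. So $B$ is the same, and $Y$ is replaced by $\{h\neq0\}$, with $h=1$ over $\Delta$. By gluing, Theorem \ref{base} therefore applies to projective families as well.
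\end{Rem}

\subsection{Bubble trees and polystable bubbles}

We now let the base point vary. Let $\Y\to H$ be a flat projective $\Q$-Gorenstein family of klt varieties over a normal variety. Suppose that the set $H^\circ$ of points with smooth fiber is nonempty. We apply Theorem \ref{base} to $S=\Y$ and $\X=\Y\times_H\Y$, with the diagonal section. Assume the hypothesis of \eqref{b4}, and let $\bar S$ be the coarse space of $\cS$. Each point of $\bar S$ determines a chain of bubbles.

Over $H^\circ$ we have $\bar S=\Y$, which gives a section of the Hilbert scheme of $\bar S/H$ over $H^\circ$. Let $H^\flat$ be the normalization of the closure of this section. Let $\cT\subset H^\flat\times_H\bar S$ be the universal subscheme. The morphism $H^\flat\to H$ is canonical, projective, and an isomorphism over $H^\circ$.

\begin{cor}[Multiscale moduli]\label{tree}
Let $\gamma$ be a germ of a curve in $H$ which meets $H^\circ$, and let $h\in H^\flat$ be the center of its lift. The chains along all the multisections of $\gamma^*\Y$ are exactly the chains parametrized by the projective scheme $\cT_h$.
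\end{cor}

\begin{proof}
The pullback of $\cT$ to the curve is proper and flat, and has the same generic fiber as $\gamma^*\Y$. By properness, every multisection has a limit in $\cT_h$. By flatness, every point of $\cT_h$ is such a limit. Now apply Theorem \ref{base}\eqref{b2}.
\end{proof}

Over a curve, we obtain both steps of \cite[Theorem 2.4]{Od1} for pairs. Let $C$ denote the K-polystable degeneration of $W$ \cite{LWX}. It has the same local volume as $W$.

\begin{cor}\label{curve}
Let $\X$ be a family over a germ of a smooth curve, whose local volume drops at $0$. Let $Z'$ be its first bubble. After a finite base change, there are families $\X'$ and $\X''$ which agree with $\X$ away from $0$, with central fibers $Z'$ and $Z''$. Here $Z''$ is a bubble with cone $C$ at infinity, and is the central fiber of a test configuration of $Z'$. We have $\hvol(\X_0)<\hvol(Z'')\le\hvol(Z')$.
\end{cor}

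\begin{proof}
Choose a rational $\zeta\in\tau$ near $\alpha\xi$ such that each $\ord(u_e)-\zeta(a_e)$ has the same sign, zero included, as $\ord(u_e)-\alpha a_e$. After a base change, $(t,t^\zeta)$ extends to a curve in $B^\circ$. The value of $G$ at its center is the same as for $(t,t^{\alpha\xi})$. So the pullback $\X'$ of $Y$ has central fiber $Z'$.

We next use a standard perturbation (cf.\ \cite{LWX}). Suppose that we are given a family whose central fiber has trivial $L$, and a pointed special test configuration of that fiber. Choose generators $z_i$ for the family, vanishing on the section, such that the test configuration is generated by $t^{-\lambda_i}z_i$ for some integers $\lambda_i$. Choose equations and an operator for the family whose restrictions to $t=0$ have $\lambda$-initial terms defining the central fiber of the test configuration. Replace $z_i$ by $t^{-\epsilon\lambda_i}z_i$, for small rational $\epsilon>0$. The rescaled equations and operator specialize to these initial terms. The zeros of $\ell$ stay away from the new central fiber, since they lie in $\{h=0\}$ for some $h\equiv1$ modulo $t$. By the dimension argument of Lemma \ref{limit}, we get a new model of the family, whose central fiber is that of the test configuration.

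Apply this to the degeneration $\cZ$ of $Z'$ in Lemma \ref{gap} and to an equivariant test configuration from $W$ to $C$, using semi-invariant generators. We get a test configuration from $Z'$ to $C$. Apply the first paragraph to it. The construction is equivariant, and $(t,t^\zeta)$ is an orbit of a one-parameter subgroup. So we obtain a test configuration from $Z'$ to a bubble $Z''$ with cone $C$. A last perturbation, applied to $\X'$, gives $\X''$. The inequalities follow from Lemma \ref{gap} and semicontinuity.
\end{proof}

\begin{ex}\label{ex.strict}
Consider $x_1x_2=(y+t)^2z(y+z+t)$, with the zero section. The central fiber degenerates to the toric cone $C=\{x_1x_2=y^2z^2\}$, so it is its own cone, with weights proportional to $(2,2,1,1)$. The bubble $Z'$ is the fiber at $t=1$, which is smooth at the origin.

Take any pointed degeneration of $Z'$ to a negative deformation $Z''$ of $C$ which respects degrees, in the sense that the graded rings form a flat degeneration of $W$ to $C$. After completing the square, its equation over $\C[[t]]$ is $q(x_1,x_2)=l_1^2l_2l_3$. Here $q$ is a nondegenerate quadratic form, and the $l_i$ are primitive affine linear forms in $y,z$. As on $Z'$, the section is the origin, $l_2(0)=0$, and $l_3=al_1+bl_2$ with $a,b\in\C((t))$. At $t=0$, the linear parts of $l_2$ and $l_3$ are proportional, and independent of that of $l_1$. So $a$ and $b$ are regular and $a(0)=0$. Hence $Z''$ has an equation $x_1x_2=l_1^2l_2^2$, and is singular at the origin. Thus $\hvol(Z'')<\hvol(Z')$ for every such degeneration.
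\end{ex}

\section{Comparison with differential geometric bubbles}

\subsection{K\"ahler--Einstein surfaces}

Let $\X\to S$ be a projective family with $n=2$, $\D=0$ and smooth general fiber. Let $s_j\to s_\infty$ be a sequence with smooth fibers $X_j$, and put $p_j=\sigma(s_j)$. Let $g_j$ be K\"ahler--Einstein metrics on $X_j$ in the classes $2\pi c_1(L_j)$ of line bundles, with bounded Einstein constants and diameters. We assume that their Gromov--Hausdorff limit, which is an orbifold \cite{BKN}, is identified with $\X_{s_\infty}$ in such a way that the inclusions $X_j\to\X$ converge. This is the kind of convergence provided by \cite{DS1}. The sequence need not lie on a curve.

We identify $\rho\in\R_{>0}$ with the point $\theta^a=\rho^a$ of $T_i$. Since $\cS\to S$ is proper, after passing to a subsequence there are $\rho_{i,j}>0$ such that $(s_j,\rho_{1,j},\dots,\rho_{k,j})$ converges to a point $b\in\tilde S$.

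\begin{Thm}[Identification for surfaces]\label{surf}
Put $r_{i,j}=\rho_{1,j}\cdots\rho_{i,j}$. For each $i$ with $b\in\Delta_i$, every pointed limit of $(X_j,r_{i,j}^{-2}g_j,p_j)$ is biholomorphic to the pointed variety $\X_{i,b}$. At a scale which tends to $0$, and whose ratio to each of these scales tends to $0$ or $\infty$, every limit is a flat cone based at its vertex.
\end{Thm}

The analytic input is that leading terms of functions do not change across a neck.

\begin{lem}\label{neck}
Suppose that K\"ahler--Einstein surfaces $(X_j,g_j,p_j)$ converge to an orbifold whose base point has type $\C^2/\Gamma$. Let $r_j\to0$, and suppose that at all scales $r_j\ll r_j'\ll1$ the limit is this cone, based at its vertex. Let $h_j\to h$ be holomorphic functions with $\sup_{B(p_j,r)}|h_j|\le Cr^d$ for $r_j\le r\le c$, where $d$ is a positive integer. Let $\varphi$ be the term of degree $d$ of $h$. Then, after passing to a subsequence, the limit of $r_j^{-d}h_j$ at scale $r_j$ is $\varphi+o(r^d)$ at infinity. Here the two cones are identified by an isometry which is independent of $h_j$.
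\end{lem}

\begin{proof}
By the Gauss--Bonnet formula, the curvature has small $L^2$ norm on the neck. We use Bando's curvature decay \cite[Proposition 3]{Ban}, in the coordinate form given by Ozuch \cite[\S6]{Oz}. It provides coordinates $x\in\R^4/\Gamma$ on the neck, for $C'r_j<|x|<c'$, with $r=|x|$ comparable to the distance from $p_j$. In them, $g_j$ differs from the flat metric by $O(\epsilon_j(r))$ in the scale invariant $C^1$ norm, where
\[
\epsilon_j(r)=r^\delta+(r_j/r)^\delta,\qquad0<\delta\le1.
\]
Since $h_j$ is harmonic, its flat Laplacian is $O(\epsilon_jr^{d-2})$. Let $a_j(r)$ be the component of $r^{-d}h_j(r\,\cdot)$ in the spherical harmonics of degree $d$. With a dot denoting $r\partial_r$, we get
\[
\ddot a_j+(2d+2)\dot a_j=O(\epsilon_j),\qquad\dot a_j=O(1).
\]
Integrating from the inner end gives $\dot a_j=O(\epsilon_j)$. So $|a_j(r)-a_j(r')|=O((r_j/r)^\delta+r'^{\,\delta})$ for $r<r'$. Any blow down of the limit function is harmonic on the cone and bounded by a multiple of $r^d$, so it is homogeneous of degree $d$. By the last estimate it equals $\varphi$.
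\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
We pass to subsequences freely. We show by induction on $i$ that, at scale $r_{i,j}$, the identifications of $X_j$ with the fibers of $\X_i$ converge to an isomorphism of the limit with $\X_{i,b}$. For $i=0$ this is our assumption. If $b\notin\Delta_i$, then $\rho_{i,j}$ has a positive limit and there is nothing to prove.

Let $b\in\Delta_i$, so that $\rho_j:=\rho_{i,j}\to0$. Rescale so that $r_{i-1,j}$ is the unit of length. Take a chart of $S_{i-1}$ as in Proposition \ref{local} at the image of $b$. Its cone is $W=\C^2/\Gamma$ with $\Gamma\ne1$, and the minimizer is the order of vanishing on $\C^2$. The coordinates $z_a$ converge on a fixed ball. The terms $\varphi_a$ of degree $w_a$ of their limits define an embedding $\varphi$ of $W$. Put
\[
m_j(r)=\max_ar^{-w_a}\sup_{B(p_j,r)}|z_a|,
\]
and let $m_0$ be the corresponding constant for $\varphi$ on the cone. Let $\vartheta_j(r)$ be the ratio of the volume of $B(p_j,r)$ to that of the Euclidean ball. Fix $\vartheta$ strictly between $1/|\Gamma|$ and $1/(|\Gamma|-1)$, and fix a small $c>0$. Let $r_j\geq\rho_j$ be the least number such that
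\begin{equation}\label{boot}
m_j\le2m_0\quad\text{and}\quad\vartheta_j\le\vartheta\qquad\text{on }[r_j,c].
\end{equation}
Then $r_j\to0$. Volume densities of orbifolds are reciprocals of integers. So by the Bishop--Gromov theorem, all limits at scales between $r_j$ and $1$ are flat cones of density $1/|\Gamma|$. By connectedness their group is $\Gamma$, and Lemma \ref{neck} applies.

Let $(Z,p)$ be the limit at scale $r_j$. Since $r_j\ge\rho_j$, the points of $B$ with $\theta=r_j$ over our sequence converge to some $b'\in\Delta$. The functions $r_j^{-w_a}z_a$ converge to a holomorphic map $\Phi\colon Z\to Y_{b'}$. By Lemma \ref{neck}, $\Phi$ is asymptotic to the embedding $\varphi$. So it is proper, and injective outside a compact set.

The orbifold $Z$ contains no compact curve. Otherwise, a multiple of its class would be represented in the smooth locus of $Z$. This would give integral classes on $X_j$ whose areas for the original metrics are positive and tend to $0$, which is impossible. Hence $\Phi$ is finite of degree one. Since $Y_{b'}$ is normal, $\Phi$ is an isomorphism.

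Suppose that $r_j/\rho_j\to\infty$. Then $\tilde u(b')=0$, so $(Z,p)\simeq(W,o)$. The densities of $Z$ at $p$ and at infinity agree, so $Z$ is the flat cone. Each $\Phi_a$ vanishes to order at least $w_a$ and grows with order at most $w_a$. So it is homogeneous, and equals $\varphi_a$. Hence $m_j\to m_0$ and $\vartheta_j\to1/|\Gamma|$ uniformly on $[r_j/2,r_j]$. This contradicts the minimality of $r_j$ in \eqref{boot}.

So $r_j/\rho_j$ is bounded. Then $b'$ is a translate of the image of $b$ in $B$, and the induction is complete. We have also seen that the limits between consecutive scales are cones. Finally, $\X_{k,b}$ has local volume $4$, so it is smooth at the base point, and all smaller scales give $\C^2$.
\end{proof}

\begin{cor}\label{surf.tree}
Let $\Y\to H$ be a family of surfaces as in Corollary \ref{tree}. Let $h_j\in H^\circ$ converge to $h\in H^\flat$, and let the fibers carry converging K\"ahler--Einstein metrics as above. Consider their rescaled limits, over all subsequences, base points and scales tending to $0$. Those which are not cones based at the vertex are, as pointed varieties, exactly the bubbles parametrized by $\cT_h$.
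\end{cor}

\begin{proof}
The map $\cT\to H^\flat$ is proper and open. So the limit points of sequences $p_j\in\Y_{h_j}$ are exactly the points of $\cT_h$. Now apply Theorem \ref{surf}.
\end{proof}

\subsection{Quintic threefolds}

Let $G_5$ be a general quintic form in $x,y,z,w$. For $s\in\A^2$, let $X_s\subset\P^4$ be the closure of
\begin{equation}\label{eq.quintic}
xy=z^2w+s_1z+s_2w+G_5.
\end{equation}
By Bertini's theorem, $X_0$ is singular only at the origin $o$, and $X_s$ is smooth for general $s$. The point $o$ is a compound Du Val singularity. We give each smooth $X_s$ its Ricci-flat metric in the class $2\pi c_1(\O(1))$. Put $C=\{xy=z^2w\}$, with the weights \eqref{spp}. Let $Z_\pm$ be as in Example \ref{ex.intro}.

\begin{Thm}[No algebraic multiscale moduli]\label{quintic}
Let $s(t)$ be a germ of a curve through $0$ with smooth general fiber, along which $s_1$ and $s_2$ have finite orders $p$ and $q$. Let $t_j\to0$. Consider the rescaled limits of $X_{s(t_j)}$, at any base points tending to $o$, which are asymptotic to $C$ and are not isomorphic to $C$.
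\begin{enumerate}
\item Such limits exist. All of them are isomorphic to $Z_+$ if $q/p>2/\sqrt3$, and to $Z_-$ otherwise.
\item For every proper surjective morphism of varieties $S'\to\A^2$, there are two germs of curves through one point of $S'$ which produce $Z_+$ and $Z_-$ respectively.
\end{enumerate}
\end{Thm}

Any modification of the space of all quintics restricts to such a morphism. Products with a fixed abelian variety give examples in every dimension $n>3$. So this theorem implies Theorem \ref{intro.met}(2).

\begin{proof}
Write $X_j=X_{s(t_j)}$, and let $p_j\in X_j$ be the origin. Again we pass to subsequences freely.

\emph{Step 1: the cone and the minimal bubble.} The $X_j$ converge to $X_0$ in the Gromov--Hausdorff sense, compatibly with the embeddings \cite{RZ, DS1}. Put $d=3+\sqrt3$, the weight of $xy-z^2w$. Since $5\wt(w)>d$, the weights \eqref{spp} degenerate $X_0$ to $C$. With its minimizing weights, the toric cone $C$ is K-polystable. By \cite{DS2, LX, LWX}, the metric tangent cone at $o$ is therefore $C$, and the metric order of vanishing is the valuation $v$ given by these weights.

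By \cite[Theorem 1.10]{Sun}, there are scales $r_j\to0$ with the following properties. The limit $(Z,p_Z)$ at scale $r_j$ is asymptotic to $C$, and is not a cone with vertex $p_Z$. At all scales between $r_j$ and $1$, the limit is $C$, based at its vertex.

By \cite[\S3.4]{DS2} (see also \cite[\S2.3]{Sun}), $Z$ is affine, and the graded ring of $\O(Z)$ for the order of growth degenerates equivariantly to $\O(C)$. Note that $\wt(w)<\wt(z)<\wt(x)<2\wt(w)$. So the functions vanishing at $p_Z$, of degree at most $\wt(w)$, $\wt(z)$ and $\wt(x)$, form spaces of dimensions $1$, $2$ and $4$. Any basis $\tilde w,\tilde z,\tilde x,\tilde y$ adapted to this flag embeds $Z$ as a hypersurface $\{P_Z=0\}$ of weighted degree $d$. The only monomials of weight $d$ are $\tilde z^2\tilde w$ and the quadratic ones in $\tilde x,\tilde y$. Since the leading term of $P_Z$ degenerates to the equation of $C$, we can scale it to be $Q(\tilde x,\tilde y)-\tilde z^2\tilde w$, with $Q$ nondegenerate.

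\emph{Step 2: sizes of linear forms.} Let $\|f\|_r$ be the averaged $L^2$ norm on $B(p_j,r)$. Let $\delta>0$ not be a weight of $\O(C)$. We use the three circle argument of \cite[\S3.2]{DS2}. There is a constant $\Lambda$ such that, for large $j$, for $\Lambda r_j\le r\le\Lambda^{-1}$ and for nonzero holomorphic $f$,
\begin{equation}\label{three}
\|f\|_r\le2^\delta\|f\|_{r/2}\quad\Longrightarrow\quad\|f\|_{r/2}<2^\delta\|f\|_{r/4}.
\end{equation}
Indeed, a sequence of counterexamples would converge to a nonzero holomorphic function on $C$. By orthogonality of its homogeneous components, that function would be homogeneous of weight $\delta$.

Let $f_j\to f_0\ne0$ be linear forms in $x,y,z,w$. Take $\delta>v(f_0)$, and iterate \eqref{three} inwards from a fixed small scale. This shows that $f_j/\|f_j\|_{r_j}$ converges to a nonzero function $f_\infty$ on $Z$, with $\deg f_\infty\le v(f_0)$. It also gives the first inequality in
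\begin{equation}\label{size}
r_j^{\,v(f_0)+o(1)}\le\|f_j\|_{r_j}\le r_j^{\,\deg f_\infty-o(1)}.
\end{equation}
For the second inequality, take $\delta<\deg f_\infty$, and iterate the contrapositive of \eqref{three} outwards from a large multiple of $r_j$.

Orthonormalize $w,z,x,y$, in this order, for $\|\cdot\|_{r_j}$. We get forms $\tilde w=w/\lambda_j$, $\tilde z=(z-c_jw)/\mu_j$, $\tilde x$ and $\tilde y$. By the bound on degrees, they converge to a basis adapted to the flag of Step 1. The limit of $\tilde z$ has degree $\wt(z)$, so the same bound forces $c_j\to0$. By \eqref{size},
\begin{equation}\label{lm}
\lambda_j=r_j^{\,3-\sqrt3+o(1)},\qquad\mu_j=r_j^{\,\sqrt3+o(1)},
\end{equation}
and each of $x,y,z,w$ has norm at most $r_j^{\wt(w)-o(1)}$.

\emph{Step 3: the equation of $Z$.} Write \eqref{eq.quintic} in the orthonormal coordinates. The coefficient of $\tilde z^2\tilde w$ is $\lambda_j\mu_j^2=r_j^{d+o(1)}$. The coefficients of $G_5$ are at most $r_j^{5\wt(w)-o(1)}$, which is negligible in comparison. The remaining terms have weighted degree at most $d$, because the change of coordinates is triangular. Divide the equation by its largest coefficient. The limit is a nonzero polynomial of weighted degree at most $d$ which vanishes on $Z$. So it is a constant multiple of $P_Z$. Since $P_Z$ involves $\tilde z^2\tilde w$, we conclude that
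\[
\frac{xy-z^2w-s_1z-s_2w}{\lambda_j\mu_j^2}\longrightarrow P_Z.
\]
The cubic, quadratic and linear parts converge separately. The cubic part shows that $z/\mu_j$ converges to a linear form, equal to $\tilde z$ modulo $\tilde w$. The quadratic part converges to a product of two linear forms. They are independent modulo $\tilde z,\tilde w$, because $Q$ is nondegenerate. Taking these three forms and $\tilde w$ as coordinates, we find
\[
Z\simeq\{xy=z^2w+az+bw\},\qquad a=\lim\frac{s_1(t_j)}{\lambda_j\mu_j},\qquad b=\lim\frac{s_2(t_j)}{\mu_j^2}.
\]
If $a=b=0$, the densities of $Z$ at $p_Z$ and at infinity agree. Then $Z$ is a cone with vertex $p_Z$, which was excluded. If $a\ne0$, then \eqref{lm} gives $r_j=|t_j|^{p/3+o(1)}$, and the finiteness of $b$ gives $q/p\ge2/\sqrt3$. If $b\ne0$, we get the opposite inequality in the same way. As $q/p$ is rational, exactly one of $a$ and $b$ is nonzero. So $Z$ is $Z_+$ or $Z_-$, as stated.

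\emph{Step 4: other base points.} Consider a limit asymptotic to $C$, at base points $p_j'\to o$ and scales $r_j'\to0$. Let $d_j$ be the distance from $p_j$ to $p_j'$, and suppose that $d_j/r_j'\to\infty$. By volume monotonicity, the limit at scale $d_j$ has the density of $C$ both at infinity and at the limit of $p_j'$. Viewed as a limit based at $p_j$, it is therefore $Z$, or $C$ based at its vertex. The density of $C$ is $6\sqrt3/27$. But every point of $Z_\pm$, and every point of $C$ other than the vertex, has density at least $1/2$. This is a contradiction. So $d_j=O(r_j')$, and the given limit is $C$ or $Z$. This proves (1).

\emph{Step 5: modifications.} Replacing $S'$ by a resolution of a suitable subvariety, we may assume that it is a smooth surface on which $s_1s_2$ has simple normal crossings. Take the monomial valuation with values $(\sqrt3,2)$ on $(s_1,s_2)$, and extend it to $\C(S')$. The two values are rationally independent. So the center is a crossing point of the divisor, at which $s_1$ and $s_2$ are units times monomials in local coordinates $y_1,y_2$, with independent exponent vectors. Consider the curves $y_i=c_it^{k_i}$ through this point, with general $c_i$, and with $k_1/k_2$ close to the ratio of the values of $y_1$ and $y_2$. Their general fibers are smooth, and they realize slopes $q/p$ on both sides of $2/\sqrt3$. Now (2) follows from (1).
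\end{proof}

\end{document}
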